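\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,mathrsfs,geometry}
\allowdisplaybreaks

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Rr}{\operatorname{Re}}
\newcommand{\Ii}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
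\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Rq}[Th]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Unconditional uniqueness of NLS multi-solitons]{On unconditional uniqueness of multi-solitons of the non-linear Schrödinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing non-linear Schrödinger equation in $\RR^d$ with a power $2<p\le 1+\frac4d$. Given finitely many solitons with distinct velocities, we prove that only one solution converges to their sum in $H^1(\RR^d)$. No rate of convergence is assumed, and there is no condition on the frequencies, on the size of the relative speeds, or on the spectrum of the linearized operators. For the remaining $L^2$-subcritical and critical powers, in any dimension, we prove uniqueness under an explicit polynomial rate.
\end{abstract}

\maketitle

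\section{Introduction}

\subsection{Generalities on multi-solitons}

This paper concerns the equation
\begin{equation}\label{NLS}\tag{NLS}
\partial_tu=i\big(\Delta u+g(u)\big),\qquad g(u)=|u|^{p-1}u,\qquad x\in\RR^d,\qquad 1<p\le1+\frac4d .
\end{equation}
We call it \emph{critical} if $p=1+\frac4d$ and \emph{subcritical} otherwise. It is locally well-posed in $H^1(\RR^d)$ (see \cite{Caz}), and the flow preserves the mass and the energy
\[
M(u)=\int|u|^2,\qquad E(u)=\int|\nabla u|^2-\frac2{p+1}\int|u|^{p+1}.
\]
For $\omega>0$, the ground state $Q_\omega=\omega^{1/(p-1)}Q_1(\sqrt\omega\,\cdot)$ is the positive radial $H^1$ solution of $\Delta Q+Q^p=\omega Q$. It is smooth, it decays exponentially with its derivatives, and $|\nabla Q_\omega|\le CQ_\omega$.

Fix $K\ge2$ and, for $k=1,\dots,K$, parameters $\omega_k>0$, $\gamma_k\in\RR$, $x_k^0\in\RR^d$ and $v_k\in\RR^d$, the $v_k$ being pairwise distinct. Set
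\[
R_k(t,x)=Q_{\omega_k}(x-x_k^0-v_kt)\,e^{i\left(\frac12v_k\cdot x+(\omega_k-\frac14|v_k|^2)t+\gamma_k\right)},\qquad R=\sum_{k=1}^KR_k .
\]
By a \emph{multi-soliton} we mean a solution $u\in\mathscr C([T,+\infty),H^1(\RR^d))$ of \eqref{NLS}, for some $T$, such that
\begin{equation}\label{multi}
\lim_{t\to+\infty}\|u(t)-R(t)\|_{H^1}=0 .
\end{equation}

\begin{Th}[Merle \cite{Me}, Martel and Merle \cite{MM}]\label{exist}
There exist $c>0$ and a multi-soliton $\varphi$ such that $\|\varphi(t)-R(t)\|_{H^1}\le e^{-ct}$ for $t$ large.
\end{Th}

Whether $\varphi$ is the only multi-soliton was left open in \cite{MM}, and the question is raised again in \cite{MaICM}. For the generalized Korteweg--de Vries equations, Martel \cite{Ma} proved uniqueness in the subcritical and critical cases, and Combet \cite{Co1} classified the multi-solitons in the supercritical case. Both use monotonicity properties which have no known counterpart for \eqref{NLS}. Chen and Jendrej \cite{CJ} obtained a classification without any assumed rate for Klein--Gordon equations, by means of Strichartz estimates with moving potentials. For the energy-critical wave equation, the recent classification of Martel and Merle \cite{MMw} assumes a rate.

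To our knowledge, outside the integrable case $d=1$, $p=3$ (for which see \cite{KT}), all uniqueness results for \eqref{NLS} assume a rate in \eqref{multi}. Le Coz, Li and Tsai \cite{LLT} work with exponential convergence and large relative speeds. Côte and Friederich \cite{CF} proved uniqueness for $d\le2$ and $3\le p\le1+\frac4d$ in the class
\begin{equation}\label{poly}
\|u(t)-R(t)\|_{H^1}=O(t^{-N}),
\end{equation}
where $N$ is large and depends on the solitons. For the critical equation with $d\le2$, Cao, Su and Zhang \cite{CSZ} reached any $N>2$, and any $N>\frac12$ if the convergence also holds in $L^2(|x|^2dx)$. They assume that the frequencies are close to each other or that the relative speeds are large.

\subsection{Main results}

Our main result removes the assumption on the rate.

\begin{Th}[Unconditional uniqueness]\label{main}
Let $2<p\le1+\frac4d$. Then every multi-soliton coincides with $\varphi$. In particular, the convergence in \eqref{multi} is always exponential.
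\end{Th}

\begin{Rq}
The theorem covers $2<p\le5$ for $d=1$, $2<p\le3$ for $d=2$ and $2<p\le\frac73$ for $d=3$. These are all the cases in which $g$ is of class $\mathscr C^2$, and they include all the powers considered in the uniqueness theorems of \cite{CF,CSZ}. For $p\ge3$, it follows that every multi-soliton has the smoothness established in \cite{CF}. The upper bound on $p$ cannot be removed, since uniqueness fails in the $L^2$-supercritical case \cite{Co2,CL}.
\end{Rq}

The proof shows that any multi-soliton satisfies \eqref{poly} for all $N$. One then concludes by the next statement, which holds in all dimensions and for all powers.

\begin{Th}[Uniqueness with an explicit rate]\label{cond}
Let $d\ge1$ and $1<p\le1+\frac4d$. Set $n=2$ in the subcritical case and $n=4$ in the critical case. If $N>n/\min(1,p-1)$, then $\varphi$ is the only multi-soliton which satisfies \eqref{poly}.
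\end{Th}

\begin{Rq}
We do not prove unconditional uniqueness for $p\le2$. In that range the non-linear terms are too large for the argument of Section \ref{sec:fast}. Our proof also uses the homogeneity of $g$, so it does not apply as it stands to the general non-linearities of \cite{CF}.
\end{Rq}

\subsection{Outline of the paper and of the proofs}

\subsubsection{The main ideas}

In Section \ref{sec:lin} we construct a quadratic form which is conserved by the flow linearized at one soliton, and which differs from the squared $L^2$ norm by an exponentially localized term. It is a variant of the number of quasi-particles of Bogoliubov's theory \cite{Bo}. The $L^2$ norm is Galilean invariant, so the forms attached to the $K$ solitons can be glued without cut-off. This avoids the error of relative size $\frac1t$ which is responsible for the large $N$ in \cite{CF}. Theorem \ref{cond} follows in Section \ref{sec:cond}.

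In Section \ref{sec:first} we extract a first rate from \eqref{multi}. The point is that \eqref{multi} includes the convergence of the phases and of the positions. We combine their equations with a localized virial identity and find that $\|\eps\|_{H^1}^2$, where $\eps$ is the modulated remainder, is bounded by the derivative of a bounded function. This leads to $\|\eps(t)\|_{H^1}=o(t^{-1/2})$.

In Section \ref{sec:fast} we show that the conserved form, evaluated at $\eps$, has a small relative variation between times $T$ and $2T$. This is compatible with the first rate only if $\eps$ decays faster than any power of $t$. In the subcritical case, the cubic terms in the variation are too large to be estimated directly. We write them as a time derivative plus terms containing a factor with local decay. The local decay estimate, proved in the Appendix, allows internal modes, embedded eigenvalues and threshold resonances.

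Several tools are classical. Modulation and coercivity come from Weinstein \cite{We}, and the localized masses and momenta from \cite{MM,MMT}. Localized virial functionals are used for the uniqueness problem in \cite{CSZ}. Quadratic corrections of modulation parameters are familiar from asymptotic stability \cite{BP}. The Appendix follows the resolvent approach to local decay of Kato \cite{Ka} and of Agmon and Hörmander \cite{AH}, with threshold expansions in the spirit of \cite{JN}.

\subsubsection{Notation}

We view $\CC$ as a real plane. Thus $g'$ and $g''$ are real differentials, and $\la f,h\ra=\Rr\int f\bar h$. We write $\|\cdot\|$ for the $L^2$ norm. We fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. We set $\rho=e^{-c\la x\ra}$, where $\la x\ra=(1+|x|^2)^{1/2}$; statements involving $\rho$ hold for every small enough $c>0$, with constants depending on $c$. The letter $\ell$ denotes a dyadic integer, and
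\[
\Omega_1=\{|x|\le2\},\quad\Omega_1^*=\{|x|\le4\},\quad
\Omega_\ell=\{\tfrac\ell2\le|x|\le2\ell\},\quad\Omega^*_\ell=\{\tfrac\ell4\le|x|\le4\ell\}\quad(\ell\ge2).
\]
A quantity is $O(t^{-\infty})$ if it is $O(t^{-m})$ for all $m$. Virial identities for $H^1$ solutions are justified by the usual regularization.

\section{The linearized flow around one soliton}\label{sec:lin}

\subsection{Known properties}

Fix $\omega>0$, write $Q=Q_\omega$ and set
\[
V=g'(Q),\qquad \cL=-\Delta+\omega-V,\qquad A=-i\cL,\qquad\Lambda=\frac2{p-1}+x\cdot\nabla .
\]
Then $\Lambda Q=2\omega\partial_\omega Q$ and
\begin{equation}\label{ker}
\cL(iQ)=0,\qquad\cL\nabla Q=0,\qquad\cL\Lambda Q=-2\omega Q,\qquad\cL(ixQ)=-2i\nabla Q .
\end{equation}
In the subcritical case $\la Q,\Lambda Q\ra>0$. In the critical case $\la Q,\Lambda Q\ra=0$, and there is a real, radial, exponentially decaying function $Y$ such that
\begin{equation}\label{kerc}
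\cL(i|x|^2Q)=-4i\Lambda Q,\qquad\cL Y=|x|^2Q,\qquad\la Y,Q\ra\ne0 .
\end{equation}
Let $Z$ be the real span of $iQ$, $\partial_jQ$, $\Lambda Q$ and $ix_jQ$, together with $i|x|^2Q$ and $Y$ in the critical case.

\begin{Prop}[Weinstein \cite{We}, Kwong \cite{Kw}]\label{wein}
The space $Z$ is invariant under $A$, and $A^n=0$ on $Z$, with $n$ as in Theorem \ref{cond}. Moreover $L^2=Z\oplus(iZ)^\perp$, and $\la\cL f,f\ra\gtrsim\|f\|_{H^1}^2$ for $f\in H^1\cap(iZ)^\perp$.
\end{Prop}

Let $P$ be the projection onto $(iZ)^\perp$ along $Z$. Then $PA=AP$, $Pi=iP^*$, and
\begin{equation}\label{coer}
\la\cL f,f\ra\ge c\|f\|_{H^1}^2-C\|(1-P)f\|^2,\qquad f\in H^1 .
\end{equation}

\subsection{A conserved form at the level of the mass}

We take $\omega=1$. To remove the generalized kernel, put
\[
\tilde\cL=P^*\cL P+(1-P)^*(1-P),\qquad\tilde A=-i\tilde\cL .
\]
The form of $\tilde\cL$ is equivalent to the squared $H^1$ norm. The operator $\tilde A$ commutes with $P$, and $\tilde AP=AP$.

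We identify $f$ with $(f,\bar f)$ and extend real-linear operators to complex-linear operators on $L^2(\RR^d,\CC^2)$, with Hermitian product $(\cdot,\cdot)$. With $\sigma_3=\mathrm{diag}(1,-1)$, the operator $\tilde A$ becomes $-i\cH$, where
\[
\cH=\sigma_3\tilde\cL=\cH_0+W,\qquad\cH_0=\sigma_3(1-\Delta).
\]
Here $\sigma_3W$ is Hermitian and $\rho^{-1}W\rho^{-1}$ is bounded on $L^2$.

The operator $\cH$ is an isomorphism from $H^1$ to $H^{-1}$ and from $H^2$ to $L^2$. Its inverse is bounded and symmetric on $H^1$ for the product $(\tilde\cL\cdot,\cdot)$, so $\cH$ is self-adjoint for this product. By interpolation between $H^1$ and $H^{-1}$, the product $(\tilde\cL|\cH|^{-1}\cdot,\cdot)$ is equivalent to that of $L^2$. For this product $\cH$ is self-adjoint and invertible on $L^2$, with domain $H^2$ and form domain $H^1$. Its spectrum is symmetric. Real even functions of $\cH$ preserve the pairs $(f,\bar f)$, and all functions of $\cH$ commute with $P$.

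Let $\Pi$ be either $0$, or the spectral projection of $\cH$ on a finite symmetric set of eigenvalues of finite multiplicity whose eigenfunctions decay exponentially. Define $\cK$ by
\begin{equation}\label{defK}
1+\cK=\tilde\cL\,\fm P,\qquad\fm=\Pi+|\cH|^{-1}(1-\Pi).
\end{equation}

\begin{Lem}\label{number}
The operator $\cK$ is symmetric, $\rho^{-1}\cK\rho^{-1}$ is bounded from $L^2$ to $H^1$, and $\cK=-1$ on $Z$. For $f\in H^1$,
\begin{gather}
\|f\|^2+\la\cK f,f\ra\ge c\|f\|^2-C\|(1-P)f\|^2,\label{Kcoer}\\
\la\cK f,Af\ra=-\la iVf,f\ra .\label{Kcons}
\end{gather}
\end{Lem}

\begin{proof}
We have $1+\cK=P^*\tilde\cL\fm P$, and $\fm$ is a positive function of $\cH$ comparable to $|\cH|^{-1}$. This gives the symmetry, the value on $Z$ and \eqref{Kcoer}. The operator $\tilde A$ is skew-symmetric for the product defined by $\tilde\cL$ and commutes with $\fm$. Hence $\la(1+\cK)f,Af\ra=\la\tilde\cL\fm Pf,\tilde APf\ra=0$ for $f\in H^2$. Since $\la f,Af\ra=\la iVf,f\ra$, we get \eqref{Kcons} on $H^2$. It extends to $H^1$ by the mapping property, which we now prove.

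The operators $1-P$ and $\tilde\cL(\fm-|\cH|^{-1})$ have finite rank and exponentially decaying kernels. So it suffices to consider
\[
\tilde\cL|\cH|^{-1}-1=\sigma_3(\sgn\cH-\sgn\cH_0)=-\frac{\sigma_3}\pi\int_\RR(\cH-is)^{-1}W(\cH_0-is)^{-1}\,ds .
\]
Both resolvents are $O(\la s\ra^{-1})$ on $L^2$ and $O(\la s\ra^{-1/2})$ from $L^2$ to $H^1$. Conjugation by $\rho^{\pm1}$ changes $\cH$ and $\cH_0$ by operators of norm $O(c)$ from $H^1$ to $L^2$. By a Neumann series, the conjugated resolvents obey the same bounds. After multiplication by $\rho^{-1}$ on both sides, the integrand is therefore $O(\la s\ra^{-3/2})$ from $L^2$ to $H^1$.
\end{proof}

For general $\omega$, we define $\cK=\cK_\omega$ by conjugation with the unitary dilation of ratio $\sqrt\omega$. Lemma \ref{number} still holds. Its mapping property also gives $|\partial_\omega\la\cK_\omega f,f\ra|\lesssim\|\rho f\|^2$, locally uniformly in $\omega$.

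\subsection{Local decay}

The following result is proved in the Appendix. We set
\[
\|F\|_\cY=\sum_\ell\ell^{1/2}\|F\|_{L^2(\RR\times\Omega_\ell)} .
\]

\begin{Prop}\label{decay}
Let $d\le3$ and $\omega=1$. The eigenvalues of $\cH$ other than $\pm1$ are finite in number, have finite multiplicity, and their eigenfunctions decay exponentially. Let $\Pi$ be the corresponding spectral projection. The spectrum of $\cH$ on the range of $1-\Pi$ lies in $\{|\tau|\ge1\}$.

Let $m$ be a bounded Lipschitz function on $\RR$ with $m(\pm1)=0$ and $|m'(\tau)|\lesssim\la\tau\ra^{-1}$. Then, for all $f\in\mathscr C(\RR,H^1)$ with compact support in $\RR\times\RR^d$,
\[
\|\rho\,m(\cH)(1-\Pi)f\|_{L^2(\RR,H^1)}\le C\|\partial_tf-\tilde Af\|_\cY .
\]
\end{Prop}

\section{Uniqueness under a polynomial rate}\label{sec:cond}

In this section we prove Theorem \ref{cond}, using Lemma \ref{number} with $\Pi=0$. Let $\cU_k(t)$ be the unitary map which removes the phase of $R_k(t)$ and then translates by $x_k^0+v_kt$, so that $\cU_kR_k=Q_{\omega_k}$. It conjugates $\partial_t-i\Delta$ to $\partial_t-i(\Delta-\omega_k)$. An index $k$ on $V,A,P,\cK$ refers here to the frequency $\omega_k$.

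\begin{Lem}\label{linear}
There is $T_0$ such that the propagator $U$ of $\partial_tz=i\big(\Delta z+\sum_kg'(R_k)z\big)$ satisfies $\|U(t,s)\|_{L^2\to L^2}\le Cs^{n-1}$ for $T_0\le t\le s$.
\end{Lem}

\begin{proof}
Let $z$ be an $H^1$ solution and $z_k=\cU_kz$. Then $\|\rho(\partial_tz_k-A_kz_k)\|\lesssim e^{-ct}\|z\|$ and $\frac d{dt}\|z\|^2=2\sum_k\la iV_kz_k,z_k\ra$. Put
\[
\mathcal N=\|z\|^2+\sum_k\la\cK_kz_k,z_k\ra,\qquad\pi_k=(1-P_k)z_k .
\]
By \eqref{Kcons}, $|\mathcal N'|\lesssim e^{-ct}\|z\|^2$. Also $\|\pi_k'-A_k\pi_k\|\lesssim e^{-ct}\|z\|$.

Fix smooth functions $\phi_k$ on $\RR^d$ such that
\begin{equation}\label{part}
\sum_k\phi_k^2=1,\qquad\phi_k=1\text{ near }v_k,\qquad\nabla\phi_k\text{ has compact support}.
\end{equation}
Applying \eqref{Kcoer} to $\cU_k(\phi_k(x/t)z)$ and summing, we get $\|z\|^2\lesssim|\mathcal N|+\sum_k\|\pi_k\|^2$ for $t$ large. Let $z_*=\sup_{[T_0,s]}\|z\|$. Since $A_k^n=0$ on the range of $1-P_k$, we have on $[T_0,s]$, for a smaller $c$,
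\[
\|\pi_k\|\lesssim s^{n-1}\|z(s)\|+e^{-cT_0}z_*,\qquad|\mathcal N|\lesssim\|z(s)\|^2+e^{-cT_0}z_*^2 .
\]
For $T_0$ large this gives $z_*\lesssim s^{n-1}\|z(s)\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cond}]
Let $u$ satisfy \eqref{poly}. Set $z=u-\varphi$, $\xi=|u-R|+|\varphi-R|$ and $\lambda=\min(1,p-1)$. Then $z$ solves the equation of Lemma \ref{linear} with a source bounded by
\[
C\big(e^{-ct}+\xi^\lambda+\xi^{p-1}\big)|z| .
\]
If $p>2$, then $\xi\le t^{-N}+t^{N(p-2)}\xi^{p-1}$. So in all cases the coefficient of $|z|$ is $O(t^{-\lambda N})$ in $L^\infty+L^{\frac{p+1}{p-1}}$.

The potential $\sum_kg'(R_k)$ is bounded, so $U$ satisfies the Strichartz estimates \cite{Caz} uniformly on intervals of length $1$. We use them on $[j,j+1]$ with the space exponents $2$ and $p+1$. For large integers $j$, they give
\[
\|z(j)-U(j,j+1)z(j+1)\|\lesssim j^{-\lambda N}\|z(j)\| .
\]
Since $N>n-1$, we have $U(j,l)z(l)\to0$ as $l\to\infty$. Hence $\|z(j)\|\lesssim\sum_{l\ge j}l^{n-1-\lambda N}\|z(l)\|$. As $\lambda N>n$, this forces $\sup_{l\ge j}\|z(l)\|=0$ for $j$ large. Thus $u=\varphi$.
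\end{proof}

\section{A first rate of convergence}\label{sec:first}

From now on $2<p\le1+\frac4d$, so that $d\le3$, and $u$ is a multi-soliton. Time is large, and $o(\cdot)$ refers to $t\to+\infty$. \emph{In Sections \ref{sec:first} and \ref{sec:fast}, relations hold up to an additive term $O(t^{-\infty})$, which is not written.} Such terms come from the exponential tails of the solitons and of $\cK$.

\subsection{\underline{Step 1}: Modulation}

Given parameters $\theta_k(t)\in\RR$, $y_k(t)\in\RR^d$ and $\tilde\omega_k(t)>0$, put
\[
\tilde\cU_kf=e^{-i\theta_k}(\cU_kf)(\cdot+y_k),\qquad w_k=\tilde\cU_ku-Q_{\tilde\omega_k},\qquad\eps=u-\sum_k\tilde\cU_k^{-1}Q_{\tilde\omega_k} .
\]
In the subcritical case we keep $\tilde\omega_k\equiv\omega_k$. We often drop the index $k$ and write $\omega$ for $\tilde\omega_k(t)$. Then $Q,V,\cL,A,P,\cK$ refer to this frequency, and $\sum$ is a sum over $k$. We impose
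\begin{equation}\label{ortho}
\la w,xQ\ra=0\quad\text{and}\quad
\begin{cases}\la w,i\Lambda Q\ra=0&\text{(subcritical case)},\\ \la w,iY\ra=\la w,|x|^2Q\ra=0&\text{(critical case)}.\end{cases}
\end{equation}
At $w=0$, the Jacobian matrix of these conditions is diagonal and invertible. By \eqref{multi} and the implicit function theorem, they define $\mathscr C^1$ parameters such that
\begin{equation}\label{conv}
\theta_k\to0,\qquad y_k\to0,\qquad\tilde\omega_k\to\omega_k,\qquad\|\eps\|_{H^1}\to0 .
\end{equation}
The remaining coordinates of $(1-P)w$ are
\[
a=\la w,Q\ra,\qquad q=\la w,i\nabla Q\ra,\qquad b=\la w,i\Lambda Q\ra,
\]
with $b=0$ in the subcritical case. We set
\[
\mu=\|\eps\|,\qquad\nu=\|\eps\|_{H^1},\qquad r=\sum(|a|+|q|+|b|),
\]
and $\bar\mu(t)=\sup_{s\ge t}\mu(s)$, $\bar\nu(t)=\sup_{s\ge t}\nu(s)$.

The function $w_k$ contains the other solitons. However, with $\delta_0=\frac1{10}\min_{j\ne k}|v_j-v_k|$, the difference $w_k-\tilde\cU_k\eps$ is exponentially small in $H^1(|x|\le2\delta_0t)$. We only use $w_k$ in this ball or against exponentially decaying weights. In particular $\|(1-P)w\|\lesssim r\lesssim\mu$.

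\begin{Prop}\label{first}
We have $\int^{+\infty}\nu^2\,dt<\infty$ and $\nu^2+\sum(|a|+|q|)=o(1/t)$. In the critical case, moreover, $\int^{+\infty}t\mu^2\,dt<\infty$.
\end{Prop}

The rest of this section proves Proposition \ref{first}. In both cases, modulation changes neither the mass nor the energy of a soliton. By \eqref{multi}, $M(u)=\sum M(R_k)$ and $E(u)=\sum E(R_k)$. Expanding these identities gives
\begin{gather}
\mu^2=-2\sum a,\label{mass}\\
\|\nabla\eps\|^2-\sum\la Vw,w\ra=\sum\Big[\big(2\omega-\tfrac12|v|^2\big)a+2v\cdot q\Big]+O\Big(\int|\eps|^3+|\eps|^{p+1}\Big).\label{energy}
\end{gather}
It follows that $\nu^2\lesssim\mu$. Then, by the Gagliardo--Nirenberg inequality,
\begin{equation}\label{small}
\int|\eps|^s\lesssim\mu^{2+(s-2)(1-d/4)}=o(\mu^2),\qquad2<s\le6 .
\end{equation}

With $\beta=\theta'+\omega_k-\omega$, the equation of $w$ is
\begin{equation}\label{eqw}
\partial_tw=Aw+i\cR(w)-i\beta(Q+w)+y'\cdot\nabla(Q+w)-\omega'\partial_\omega Q,
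\end{equation}
where $\cR(z)=g(Q+z)-g(Q)-Vz$. Let $\cG(z)$ be the real function with gradient $\cR(z)$ and $\cG(0)=0$, and let $\cR_3(z)=\cR(z)-\frac12g''(Q)(z,z)$. At fixed $z$, we have $\nabla_x\cG=\nabla Q\,\Rr\cR_3$. Considering separately $|z|\le Q/2$ and $|z|\ge Q/2$, one finds
\begin{equation}\label{point}
|\cR'(z)|\lesssim Q^{p-2}|z|+|z|^{p-1}\lesssim|z|+|z|^2,\qquad Q|\cR_3(z)|\lesssim Q^{\min(1,p-2)}|z|^3 .
\end{equation}
If $p>3$, these bounds are meant for bounded $z$. This suffices, since then $d=1$.

\begin{Lem}\label{mod}
We have $\Mod:=\sum(|\beta|+|y'|+|\omega'|)\lesssim r+\mu^2$, and
\begin{equation}\label{aq}
|a'|+|q'|\lesssim\mu^2,\qquad q=-\tfrac14M(Q)y'+O(\mu^2).
\end{equation}
The function $\alpha=\frac1{2\omega}\big(b+\theta\la Q,\Lambda Q\ra\big)$ tends to $0$ and satisfies
\begin{equation}\label{alpha}
\alpha'=a+\frac1{4\omega}\la(2V+x\cdot\nabla V)w,w\ra+O(r\mu)+o(\mu^2)=a+O(\mu^2).
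\end{equation}
In the critical case, there is a constant $c_*>0$ such that
\begin{equation}\label{crit}
b=c_*\frac{\omega'}{\omega^2}+O(\mu^2),\qquad b'=2\omega a+O(\mu^2),\qquad\theta'=\omega-\omega_k+O(\mu^2).
\end{equation}
\end{Lem}

\begin{proof}
We pair \eqref{eqw} with elements $h$ of $iZ$. We use $\la Aw,h\ra=\la w,\cL(ih)\ra$, the identities \eqref{ker} and \eqref{kerc}, and \eqref{ortho}. By \eqref{small}, $\la i\cR(w),h\ra=O(\mu^2)$. Up to $O(\mu^2+\mu\Mod)$, the choices $h=Q$, $i\nabla Q$ and $xQ$ give
\[
a'=0,\qquad q'=0,\qquad 2q+\tfrac12M(Q)y'=0 .
\]
In the critical case, and up to the same error, $h=|x|^2Q$ and $h=iY$ give
\[
4b=-\omega'\la\partial_\omega Q,|x|^2Q\ra=\frac{\|xQ_1\|^2}{2\omega^2}\,\omega',\qquad\beta\la Q,Y\ra=0 .
\]
Finally $h=i\Lambda Q$ gives, in both cases,
\[
b'+\beta\la Q,\Lambda Q\ra=2\omega a+\la\cR(w),\Lambda Q\ra+O(\mu\Mod).
\]
The bound on $\Mod$, \eqref{aq} and \eqref{crit} follow. By homogeneity, $g''(Q)\Lambda Q=2V+x\cdot\nabla V$. Since $|\Lambda Q|\lesssim\la x\ra Q$, \eqref{point} and \eqref{small} yield
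\[
\la\cR(w),\Lambda Q\ra=\tfrac12\la(2V+x\cdot\nabla V)w,w\ra+o(\mu^2).
\]
This gives \eqref{alpha}, because $\beta=\theta'$ in the subcritical case.
\end{proof}

\subsection{\underline{Step 2}: Integrability of the remainder}

Let $X(t,x)$ be a smooth vector field supported in $|x|\le2\delta_0t$. Set $\mathsf T=X\cdot\nabla+\frac12\dv X$ and $\cV_X=\Ii\int X\cdot\nabla w\,\bar w=\la\mathsf Tw,iw\ra$. From \eqref{eqw} and integrations by parts,
\begin{equation}\label{virial}
\begin{aligned}
\cV_X'={}&2\sum_{j,l}\Rr\int\partial_jX_l\,\partial_jw\,\partial_l\bar w-\frac12\int\Delta\dv X\,|w|^2+\la(X\cdot\nabla V)w,w\ra\\
&+\Ii\int(\partial_tX-y'\cdot\nabla X)\cdot\nabla w\,\bar w+2\la\mathsf Tw,\beta Q+iy'\cdot\nabla Q-i\omega'\partial_\omega Q\ra\\
&+\int\Big[\dv X\big(2\cG(w)-\Rr(\cR(w)\bar w)\big)+2X\cdot\nabla Q\,\Rr\cR_3(w)\Big].
\end{aligned}
\end{equation}

\begin{Lem}\label{master}
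There is a function $\Phi$ tending to $0$ such that $\mu^2\le C\Phi'+C\nu^2/t$.
\end{Lem}

\begin{proof}
Let $\psi$ be smooth, radial and convex, equal to $|x|^2/2$ for $|x|\le2$ and affine in $|x|$ for $|x|\ge4$. For a large constant $L$, take
\[
X=\chi\Big(\frac x{\delta_0t}\Big)L(\nabla\psi)\Big(\frac xL\Big),\qquad\chi_L=\chi\Big(\frac xL\Big).
\]
By convexity, the first term of \eqref{virial} is at least $2\int\chi_L^2|\nabla w|^2-C_L\nu^2/t$. The next two add up to $\la(x\cdot\nabla V)w,w\ra+O(L^{-2}\mu^2)$ for $t$ large. The second line is $O_L(\nu^2/t+\Mod\,\mu)$, and the third is $o(\mu^2)$ by \eqref{small} and \eqref{point}.

Set $\Phi_0=\sum(\cV_X/\omega-4\alpha)$. By \eqref{alpha}, the terms in $x\cdot\nabla V$ cancel in $\Phi_0'$. By \eqref{mass}, $-4\sum a=2\mu^2$. Hence
\[
\Phi_0'\ge2\mu^2+\sum\frac2\omega\Big(\int\chi_L^2|\nabla w|^2-\la Vw,w\ra\Big)-\Big(\frac C{L^2}+o(1)\Big)\mu^2-C_L\Big(r\mu+\frac{\nu^2}t\Big).
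\]
Applying \eqref{coer} to $\chi_Lw$, we find $c_0\in(0,1)$ independent of $L$ such that
\[
\frac1\omega\Big(\int\chi_L^2|\nabla w|^2-\la Vw,w\ra\Big)\ge-(1-c_0)\|\chi_Lw\|^2-Cr^2-\frac C{L^2}\mu^2 .
\]
Moreover $\sum\|\chi_Lw\|^2\le\mu^2$. We fix $L$ large and obtain
\begin{equation}\label{Phi0}
\Phi_0'\ge c_0\mu^2-Cr^2-C\nu^2/t .
\end{equation}

It remains to deal with $r^2$. By \eqref{conv} and Lemma \ref{mod},
\[
(a\alpha)'=a^2+o(\mu^2),\qquad\big(-\tfrac14M(Q)\,q\cdot y\big)'=|q|^2+o(\mu^2).
\]
In the critical case, \eqref{crit} also gives
\[
\Big(\frac b\omega(\omega-\omega_k)-2a\theta\Big)'=2a(\omega-\omega_k-\theta')+\frac{b\omega'}\omega+o(\mu^2)=\frac\omega{c_*}b^2+o(\mu^2).
\]
Let $\Theta$ be the sum over $k$ of the quantities differentiated here. Then $\Theta\to0$ and $\Theta'\ge cr^2-o(\mu^2)$. We take $\Phi=\Phi_0+C\Theta$ with $C$ large.
\end{proof}

By Lemma \ref{mod}, the sum on the right of \eqref{energy} equals $\Phi_1'+O(\mu^2)$, where
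\[
\Phi_1=\sum\Big[\big(2\omega-\tfrac12|v|^2\big)\alpha-\tfrac12M(Q)\,v\cdot y\Big]\longrightarrow0 .
\]
Thus $\nu^2\le\Phi_1'+C\mu^2\le\Phi_1'+C\Phi'+C\nu^2/t$. The last term is absorbed for $t$ large, and we conclude that
\begin{equation}\label{int}
\int^{+\infty}\nu^2\,dt<\infty .
\end{equation}

\subsection{\underline{Step 3}: Pointwise bounds}

Put $D(t)=t^{-2}+\int_t^\infty\nu(s)^2\frac{ds}s$. By \eqref{int}, $D$ is integrable and $D=o(1/t)$. We show that
\begin{equation}\label{pointD}
\bar\nu^2+\sum(|a|+|q|)\lesssim D .
\end{equation}
With $\phi_k$ as in \eqref{part}, consider as in \cite{MM} the localized masses and momenta
\[
\int\phi_k(x/t)^2|u|^2,\qquad\Ii\int\phi_k(x/t)^2\,\bar u\,\big(\nabla-\tfrac i2v_k\big)u .
\]
The solitons are exponentially small where $\nabla\phi_k(x/t)\ne0$, so the derivatives of these quantities are $O(\nu^2/t)$. Their limits are $M(Q)$ and $0$. With $w_k^\sharp=\tilde\cU_k(\phi_k(x/t)\eps)$, this means that
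\begin{equation}\label{local}
2a+\|w^\sharp\|^2=O(D),\qquad-2q+\Ii\int\overline{w^\sharp}\,\nabla w^\sharp=O(D).
\end{equation}
In particular $|a|+|q|\lesssim\mathcal E:=\bar\nu^2+D$. We also have
\[
\|\nabla\eps\|^2=\sum\Big[\|\nabla w^\sharp\|^2+v\cdot\Ii\int\overline{w^\sharp}\,\nabla w^\sharp+\tfrac14|v|^2\|w^\sharp\|^2\Big]+O(\mu^2/t^2).
\]
Inserting this and \eqref{local} in \eqref{energy} gives $\sum\la\cL w^\sharp,w^\sharp\ra=O(D)+o(\mu^2)$. By \eqref{coer}, $\nu^2\lesssim D+r^2$.

We claim that $r^2=o(\mathcal E)$. Only $b$, in the critical case, needs an argument. By \eqref{crit}, $|b'|\lesssim\mathcal E(t)$ on $[t,\infty)$. Averaging the first relation of \eqref{crit} over $[t,t+h]$, with $h\ge1$, we get
\[
|b(t)|\lesssim\frac{\varpi(t)}h+h\,\mathcal E(t),\qquad\varpi(t)=\sup_{s\ge t}|\omega(s)-\omega_k|\to0 .
\]
The choice $h=1+(\varpi/\mathcal E)^{1/2}$ proves the claim. Hence $\bar\nu^2\lesssim D+o(\bar\nu^2)$, and \eqref{pointD} follows.

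\subsection{\underline{Step 4}: An improvement in the critical case}

Integrating the inequality of Lemma \ref{master} gives
\begin{equation}\label{tail}
\int_t^\infty\mu^2\le-C\Phi(t)+CD(t).
\end{equation}
In the critical case $\alpha=b/(2\omega)$. By \eqref{pointD}, each term of $\Phi$ is then either $O(D)$, or of the form $b\,h(\omega)$ with $h$ smooth. By \eqref{crit}, $b\,h(\omega)$ is the derivative of a bounded function, up to $O(\mu^2)$. So the primitive of $\Phi$ is bounded. Integrating \eqref{tail} gives $\int^{+\infty}t\mu^2\,dt<\infty$, which completes the proof of Proposition \ref{first}.

\section{Fast convergence and proof of Theorem \ref{main}}\label{sec:fast}

In this section $\cK$ is defined with the projection $\Pi$ of Proposition \ref{decay}.

\subsection{\underline{Step 1}: An almost conserved quantity}

For each soliton, set
\[
I=\la\cK w,w\ra-2a .
\]
By \eqref{mass}, $\sum I=\sum\big(\|w^\sharp\|^2+\la\cK w^\sharp,w^\sharp\ra\big)$. So \eqref{Kcoer} gives
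\begin{equation}\label{muI}
\mu^2\lesssim\sum|I|+r^2 .
\end{equation}

\begin{Prop}\label{var}
As $T\to+\infty$, we have $|I(2T)-I(T)|\le o(1)\,\bar\mu(T)^2$.
\end{Prop}

We first compute $I'$. Since $g(Q+z)\overline{(Q+z)}$ is real,
\begin{equation}\label{gauge}
\cD(z):=\Rr\big(i\cR(z)\bar z\big)=-Q\Rr\big(i\cR(z)\big)-\Rr\big(i(Vz)\bar z\big).
\end{equation}
Using the first expression for $|z|\le Q$ and the second for $|z|\ge Q$, we get from \eqref{point}
\begin{equation}\label{Dloc}
|\nabla_z\cD(z)|\lesssim Q^{\min(1,p-2)}|z|^2 .
\end{equation}
Now differentiate $I$ by means of \eqref{eqw}. By \eqref{Kcons} and \eqref{gauge},
\[
2\la\cK w,Aw\ra-2\la i\cR(w),Q\ra=2\int\cD(w).
\]
The function $h=-i\beta Q+y'\cdot\nabla Q-\omega'\partial_\omega Q$ belongs to $Z$, so $2\la\cK w,h\ra=-2\la w,h\ra$. This cancels the modulation terms of $-2a'$, whose sum is $2\la w,h\ra$. The other modulation terms are $O(\Mod\,\mu^2)$ by the mapping property of $\cK$. Therefore
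\begin{equation}\label{dI}
I'=2\cC(w)+O(\Mod\,\mu^2),\qquad\cC(f):=\la\cK f,i\cR(f)\ra+\int\cD(f).
\end{equation}

Let $\mu_3=\|\eps\|+\|\eps\|_{L^3}$. The function $\partial_t\eps-i\Delta\eps$ is the sum of a term of size $O(\mu)$ in $L^2$ and of a term bounded pointwise by $C|\eps|^p$. The norm of the latter in $L^{(p+1)/p}$ is $O(\nu^{p-1}\|\eps\|_{L^{p+1}})$. By the Strichartz estimates, applied backward on short intervals, all Strichartz norms of $\eps$ on $[t-1,t]$ are $O(\mu(t))$. The pair $(\frac{12}d,3)$ is admissible and $\frac{12}d\ge4$, so
\begin{equation}\label{stri}
\int_{t-1}^t\mu_3^4\lesssim\mu(t)^4 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{var} in the critical case]
We have $\|\rho^{-1}\cK w\|_{L^6}\lesssim\mu$ and, by interpolation, $\||\eps|^2+|\eps|^3\|_{L^{6/5}}\lesssim\mu_3^2$. With \eqref{Dloc} this gives $|I'|\lesssim\mu_3^3$. By Proposition \ref{first} and the Cauchy--Schwarz inequality,
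\begin{equation}\label{L1}
\int_T^{3T}\mu=o(1).
\end{equation}
Hence \eqref{stri} yields $\int_T^{2T}|I'|\lesssim\int_T^{3T}\mu^3=o(1)\bar\mu(T)^2$.
\end{proof}

\subsection{\underline{Step 2}: Local decay in the subcritical case}

In Steps 2 and 3 the equation is subcritical. We fix one soliton and rescale so that its frequency is $1$. By Proposition \ref{first} and Lemma \ref{mod},
\begin{equation}\label{eta}
r+\Mod=o(1/t),\qquad\eta:=\bar\nu(T/2)+T^{-1}=o(T^{-1/2}).
\end{equation}
Let $J=[T/2,4T]$, and let $L$ now be a dyadic integer with $T^{1/3}\le L<2T^{1/3}$. Fix a smooth function $\vartheta$ supported in $[\frac12,4]$ and equal to $1$ on $[1,2]$. Put
\[
\tilde w=\vartheta(t/T)\chi(x/L)\,w,\qquad F=\partial_t\tilde w-\tilde A\tilde w .
\]

\begin{Lem}\label{source}
We have $\|F\|_\cY=o(T^{-1/2})$.
\end{Lem}

\begin{proof}
For dyadic $\ell\le\delta_0T/10$, set
\[
n_\ell(t)=\|\nabla w\|_{L^2(\Omega^*_\ell)}+\ell^{-1}\|w\|_{L^2(\Omega^*_\ell)},\qquad\Gamma_\ell=\eta^2(\ell+T\ell^{-2}).
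\]
Let $\delta=\frac18\min(1,p-2)$, so that $\eta^{p-2}\le T^{-4\delta}$. We first prove the Morawetz estimates
\begin{equation}\label{mora}
\int_Jn_\ell^2\lesssim T^{2\delta}\Gamma_\ell\quad\text{for all }\ell,\qquad\int_Jn_\ell^2\lesssim\Gamma_\ell\quad\text{for }\ell\ge T^\delta .
\end{equation}
We apply the Gagliardo--Nirenberg inequality to a localization of $w$. Since $n_\ell\lesssim\eta$ and $d(p-1)\ge1$, it gives
\begin{equation}\label{GN}
\int_{\Omega_\ell}|w|^{p+1}\lesssim\eta^{p+\frac12}n_\ell^{1/2}\lesssim\eta^{p-2}\big(n_\ell^2+\eta^{10/3}\big),\qquad\int_{\Omega_\ell}|w|^{2p}\lesssim\eta^{2p-1}n_\ell .
\end{equation}
Note also that $T\eta^{10/3}\le T^{1/3}\eta^2\le\Gamma_\ell$.

Let $\psi$ now be smooth and radial, zero for $|x|\le\frac18$, with second radial derivative positive for $\frac18<|x|<8$ and zero beyond. It is convex, and uniformly convex for $\frac14\le|x|\le4$. For $\ell\ge T^\delta$, we integrate \eqref{virial} over $J$ with $X=\chi(x/(\delta_0t))(\nabla\psi)(x/\ell)$. This field is bounded, vanishes for $|x|\le\ell/8$, and satisfies $|\nabla X|\lesssim|x|^{-1}$. The terms with a factor $Q$ or $V$ are $O(T^{-\infty})$. The boundary terms, the terms in $y'$ and those where $\chi$ is differentiated contribute $O(\eta^2)$. So does the non-linear term in the region $|x|\gtrsim T$. Thus
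\[
\frac1\ell\int_Jn_\ell^2\lesssim\eta^2+\frac{T\eta^2}{\ell^3}+\sum_{\ell/8\le\ell'\le\delta_0T/10}\frac1{\ell'}\int_J\int_{\Omega_{\ell'}}|w|^{p+1}.
\]
Let $B=\max_\ell\Gamma_\ell^{-1}\int_Jn_\ell^2$. Since $\frac\ell{\ell'}\Gamma_{\ell'}\lesssim\Gamma_\ell$ in the sum, \eqref{GN} gives
\[
\int_Jn_\ell^2\lesssim\Gamma_\ell\big(1+T^{-4\delta}(1+B)\log T\big),\qquad\ell\ge T^\delta .
\]
For $\ell\le T^\delta$ we simply have $\int_Jn_\ell^2\lesssim T\eta^2\le T^{2\delta}\Gamma_\ell$. Hence $B\lesssim T^{2\delta}$, and \eqref{mora} follows.

We now go through the terms of $F$, which are given by \eqref{eqw}.
\begin{itemize}
\item The derivative of $\vartheta$ contributes $O(L^{1/2}T^{-1/2}\eta)$ to $\|F\|_\cY$.
\item The commutator of $\Delta$ with $\chi(x/L)$ contributes $O(L^{-1/2}\Gamma_L^{1/2})=O(\eta)$, by \eqref{mora}.
\item The modulation terms and $(A-\tilde A)\tilde w=(A-\tilde A)(1-P)\tilde w$ contribute $o(T^{-1})\,T^{1/2}(1+L^{1/2}\eta)$, by \eqref{eta}.
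\item We have $|\cR(w)|\lesssim Q^{p-2}|w|^2+|w|^p$. The first term contributes $O(T^{1/2}\eta^2)$. For $\ell\le2L$ we have $\Gamma_\ell\lesssim T\eta^2\ell^{-2}$, so \eqref{GN} and \eqref{mora} give
\[
\ell\int_J\int_{\Omega_\ell}|w|^{2p}\lesssim\ell\,\eta^{2p-1}T^{\frac12+\delta}\Gamma_\ell^{1/2}\lesssim T^{1+\delta}\eta^{2p}\le T^{-7\delta}\eta^2 .
\]
There are $O(\log T)$ such $\ell$, so the second term contributes $o(\eta)$.
\end{itemize}
Each of these is $o(T^{-1/2})$.
\end{proof}

We isolate a smooth part of $\tilde w$ by setting
\[
f=SP\tilde w,\qquad S=\Pi+2(1+\cH^2)^{-1}(1-\Pi),\qquad\text{so that }\|f\|_{H^2}\lesssim\mu .
\]
Up to $O(r)$ in $H^1$, we have
\[
\tilde w-f=m_1(\cH)(1-\Pi)\tilde w,\qquad\tilde A(\fm-1)f=m_2(\cH)(1-\Pi)\tilde w,
\]
where
\[
m_1(\tau)=\frac{\tau^2-1}{\tau^2+1},\qquad m_2(\tau)=2i\,\frac{\tau-\sgn\tau}{1+\tau^2}\,\mathbf 1_{|\tau|\ge1}.
\]
Proposition \ref{decay} applies to both multipliers. With Lemma \ref{source} and \eqref{eta}, we obtain
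\begin{equation}\label{good}
\|\sigma\|_{L^2(T,2T)}=o(T^{-1/2}),\qquad\sigma(t):=\|\rho(\tilde w-f)\|_{H^1}+\|\rho\tilde A(\fm-1)f\| .
\end{equation}

\subsection{\underline{Step 3}: Control of the cubic terms}

\begin{proof}[Proof of Proposition \ref{var} in the subcritical case]
By \eqref{dI} and \eqref{eta}, it suffices to bound $\int_T^{2T}\cC(w)$. Fix $c_1>0$ such that the mapping property of Lemma \ref{number} holds with $c=c_1$ and $Q^{\min(1,p-2)}\lesssim e^{-c_1|x|}$. We use \eqref{good} with $c\le\frac{c_1}4\min(1,p-2)$. Since $\cC$ is exponentially localized, we may replace $\cC(w)$ by $\cC(\tilde w)$ on $[T,2T]$.

Next we replace $\tilde w$ by $f$. Let $h=|\tilde w|+|f|$. By \eqref{Dloc}, \eqref{point} and Lemma \ref{number},
\begin{gather*}
\int|\cD(\tilde w)-\cD(f)|\lesssim\|\rho(\tilde w-f)\|_{L^3}\|h\|_{L^3}^2,\qquad
|\la\cK(\tilde w-f),i\cR(f)\ra|\lesssim\sigma\mu^2,\\
|\la\cK\tilde w,i(\cR(\tilde w)-\cR(f))\ra|\lesssim\|\rho^{-1}\cK\tilde w\|_{L^6}\Big(\|\rho(\tilde w-f)\|_{L^3}\|h\|+\|\rho(\tilde w-f)\|_{L^6}\|h\|_{L^3}^2\Big).
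\end{gather*}
So $|\cC(\tilde w)-\cC(f)|\lesssim\sigma\mu_3^2$. By \eqref{good} and \eqref{stri}, the integral of this quantity over $[T,2T]$ is $o(1)\bar\mu(T)^2$.

It remains to treat $\cC(f)$. Let $\zeta=\chi(c_1x/\log T)$. Since $f=Pf$, \eqref{defK} gives $(1+\cK)f=i\tilde A\fm f$. By the localization of $\cC$,
\begin{align*}
\cC(f)&=\la(1+\cK)f,i\zeta\cR(f)\ra+O(\mu^3/T)\\
&=\la\tilde Af,\zeta\cR(f)\ra+\la\tilde A(\fm-1)f,\zeta\cR(f)\ra+O(\mu^3/T).
\end{align*}
By our choice of $c$, $\|\rho^{-1}\zeta\cR(f)\|\lesssim\mu^2+T^{2c/c_1}\mu^p\lesssim\mu^2$. So the second term is $O(\sigma\mu^2)$. For the first, we use $\tilde Af=\partial_tf-SPF$ and find
\[
\la\tilde Af,\zeta\cR(f)\ra=\frac d{dt}\int\zeta\,\cG(f)+O(\|F(t)\|\mu^2),\qquad\int\zeta\,\cG(f)=O(\mu^3).
\]
By \eqref{good} and Lemma \ref{source}, $\int_T^{2T}(\sigma+\|F(t)\|)\,dt=o(1)$. Hence $|\int_T^{2T}\cC(f)|\le o(1)\bar\mu(T)^2$.
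\end{proof}

\subsection{\underline{Step 4}: End of the proof}

We treat both cases together. By Proposition \ref{first},
\[
\Sigma(T)=\sup_{t\ge T}\,(t/T)^{1/2}\mu(t)^2
\]
is finite. It satisfies $\bar\mu(t)^2\le\Sigma(t)\le(T/t)^{1/2}\Sigma(T)$ for $t\ge T$. Since $I\to0$, summing Proposition \ref{var} over the intervals $[2^jT,2^{j+1}T]$ gives
\[
|I(T)|\le o(1)\Sigma(T).
\]
By \eqref{aq} and Proposition \ref{first}, $|(a^2+|q|^2)'|\le o(1)\mu^2/t$. Hence $a(T)^2+|q(T)|^2\le o(1)\Sigma(T)$.

In the critical case we also need $b$. We have $2a=\la\cK w,w\ra-I=O(\Sigma)$, so \eqref{crit} gives $|(b^2)'|\lesssim\mu\Sigma$. By \eqref{L1} and a dyadic summation, $b(T)^2\le o(1)\Sigma(T)$.

We insert these bounds in \eqref{muI} and restore the terms omitted by convention:
\[
\mu(t)^2\le o(1)\Sigma(t)+O(t^{-\infty}).
\]
Multiply by $(t/T)^{1/2}$ and take the supremum over $t\ge T$. For $T$ large this gives $\Sigma(T)\le\frac12\Sigma(T)+O(T^{-\infty})$. Thus $\mu=O(t^{-\infty})$.

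Since $\nu^2+\Mod\lesssim\mu$, the same holds for $\nu$ and $\Mod$. Integrating from $+\infty$ with \eqref{conv}, we find that $\tilde\omega_k-\omega_k$, $y_k$ and $\theta_k$ are $O(t^{-\infty})$. So $u$ satisfies \eqref{poly} for every $N$, and Theorem \ref{cond} gives $u=\varphi$. This proves Theorem \ref{main}. \qed

\appendix
\section{Proof of Proposition \ref{decay}}

By the symmetry of $\cH$, we only consider spectral parameters $z$ with $\Rr z\ge0$. Write $z=1+\kappa^2$ with $\Ii\kappa>0$. Then
\[
(\cH_0-z)^{-1}=\mathrm{diag}\big((-\Delta-\kappa^2)^{-1},\,-(-\Delta+2+\kappa^2)^{-1}\big).
\]
The first entry is the convolution with
\[
G_\kappa(x)=\frac i{2\kappa}e^{i\kappa|x|}\ \ (d=1),\qquad\frac i4H_0^{(1)}(\kappa|x|)\ \ (d=2),\qquad\frac{e^{i\kappa|x|}}{4\pi|x|}\ \ (d=3).
\]
Set $\|f\|_\cB=\sum_\ell\ell^{1/2}\|f\|_{L^2(\Omega_\ell)}$ and $\|f\|_{\cB^*}=\sup_\ell\ell^{-1/2}\|f\|_{L^2(\Omega_\ell)}$. We use the estimate of Agmon and Hörmander \cite{AH}:
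\begin{equation}\label{AH}
\|G_\kappa*f\|_{\cB^*}\le C\kappa^{-1}\|f\|_\cB,\qquad\kappa\ge1 .
\end{equation}

\subsection{The weighted resolvent}

Put $\cM_0=\rho(\cH_0-z)^{-1}\rho$ and $W_1=\rho^{-1}W\rho^{-1}$. For non-real $z$,
\[
\cM(\kappa):=\rho(\cH-z)^{-1}\rho=(1+\cM_0W_1)^{-1}\cM_0 .
\]
The operator $\cM_0$ is compact. By the formulas for $G_\kappa$, it extends holomorphically to a neighborhood of $\{\kappa>0\}$. By the analytic Fredholm theorem, $\cM$ extends meromorphically, with residues of finite rank. Since $\cH$ is self-adjoint for an equivalent product, $-is(\cH-\tau-is)^{-1}$ converges strongly, as $s\to0^+$, to the spectral projection $\Pi_\tau$ on $\{\tau\}$. So the real poles $\tau>1$ are simple, they are exactly the eigenvalues, and the polar part is $\rho\Pi_\tau\rho/(\tau-z)$. By \eqref{AH}, $\|\cM(\kappa)\|\lesssim\kappa^{-1}$ for large real $\kappa$.

We claim that
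\begin{equation}\label{thr}
\|\cM(\kappa)\|\lesssim|\kappa|^{-2}\qquad\text{for small }\kappa\ne0\text{ with }0\le\arg\kappa\le\tfrac\pi2 .
\end{equation}
Call a scalar or operator-valued function \emph{regular} if it has the form $\kappa^{-j}\Psi(\kappa,\kappa\log\kappa)$, with $\Psi$ holomorphic near $0\in\CC^2$. Consider the first non-zero homogeneous part of $\Psi$. It shows that the norm of a non-zero regular function is comparable to $|\kappa|^{j_1}|\log|\kappa||^{j_2}$ for some integers $j_1,j_2$, uniformly in the sector of \eqref{thr}.

By the formulas for $G_\kappa$, we have $\cM_0=\lambda(\kappa)B_0+\Psi_0(\kappa,\kappa\log\kappa)$. Here $B_0$ has rank one, $\Psi_0$ is holomorphic with compact values, and $\lambda(\kappa)$ is $\kappa^{-1}$, $\log\kappa$ or $0$ for $d=1,2,3$. Approximating $\Psi_0(0)W_1$ by an operator of finite rank, we write $\cM_0W_1=\mathcal F+\mathcal S$. The operator $\mathcal F$ is regular, with range in a fixed finite-dimensional space. The operator $\mathcal S$ is holomorphic in $(\kappa,\kappa\log\kappa)$, with norm at most $\frac12$. We invert $1+\mathcal S$ by a Neumann series, and then $1+\mathcal F(1+\mathcal S)^{-1}$ by Cramer's rule. Thus $\cM$ is the quotient of a regular function by a non-zero scalar regular function.

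It follows that $\|\cM(\kappa)\|$ is comparable, in the whole sector, to a function of $|\kappa|$ alone. On the ray $\arg\kappa=\frac\pi4$, we have $\|\cM\|\lesssim|\Ii z|^{-1}=|\kappa|^{-2}$. This proves \eqref{thr}.

In particular, eigenvalues do not accumulate at $1$. The spectrum in $(-1,1)$ is discrete by Weyl's theorem. So there are finitely many eigenvalues $\tau\ne\pm1$, each of finite multiplicity, and the rest of the spectrum lies in $\{|\tau|\ge1\}$.

An eigenfunction satisfies $(\cH_0-\tau)\phi=-W\phi$, and $\widehat{W\phi}$ is holomorphic in a strip around $\RR^d$. The components of $\hat\phi$ are obtained by division by $|\xi|^2+1\mp\tau$. If such a symbol vanishes on a real sphere, then $\hat\phi\in L^2$ forces the numerator to vanish there too. So $\hat\phi$ is holomorphic in a smaller strip, and $\phi$ decays exponentially by the Paley--Wiener theorem.

The first part of the proposition is proved. We have also obtained
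\begin{equation}\label{LAP}
\|\rho(\cH-\tau-i0)^{-1}(1-\Pi)\rho\|\lesssim\kappa^{-1}+\kappa^{-2},\qquad\tau=1+\kappa^2>1 .
\end{equation}

\subsection{Removal of one weight}

Let $\|h_0\|=1$, $f_0=(1-\Pi)\rho h_0$ and $\phi=(\cH-\tau-i0)^{-1}f_0$. For $0\le\tau<1$, the spectral theorem gives $\|\phi\|\lesssim(1-\tau)^{-1}$. For $\tau=1+\kappa^2>1$, we claim that
\begin{equation}\label{Bstar}
\|\phi\|_{\cB^*}\lesssim\kappa^{-1}+\kappa^{-2}.
\end{equation}
We have $\phi=(\cH_0-\tau-i0)^{-1}h$ with $h=(h_1,h_2)=f_0-W\phi$, and $\|\rho^{-1}h\|\lesssim1+\kappa^{-2}$ by \eqref{LAP}. The second component of $\phi$ satisfies \eqref{Bstar} even in $L^2$. If $\kappa\ge1$, the first one is bounded by \eqref{AH}.

Let $\kappa\le1$. The explicit kernels satisfy $\|G_\kappa\|_{\cB^*}\lesssim\kappa^{(d-3)/2}$ and $\|G_\kappa(\cdot-y)-G_\kappa\|_{\cB^*}\lesssim\la y\ra^C$. Hence
\[
\|G_\kappa*h_1\|_{\cB^*}\lesssim\kappa^{(d-3)/2}|\hat h_1(0)|+\kappa^{-2}.
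\]
Since $\sigma_3W$ is Hermitian, \eqref{LAP} gives
\[
c_d\,\kappa^{d-2}\int_{\mathbb S^{d-1}}|\hat h_1(\kappa\xi)|^2\,d\xi=\Ii(\phi,\sigma_3h)=\Ii(\phi,\sigma_3f_0)\lesssim\kappa^{-2}.
\]
Also $|\hat h_1(\kappa\xi)-\hat h_1(0)|\lesssim\kappa^{-1}$ for $|\xi|=1$. So $|\hat h_1(0)|\lesssim\kappa^{-d/2}+\kappa^{-1}$, and \eqref{Bstar} follows.

\subsection{Conclusion}

Let $v\in H^2$ have compact support, let $\tau\ne\pm1$ be real, and put $v_\tau=(\cH-\tau)v$. The operators $\sigma_3\cH$ and $\sigma_3\Pi$ are Hermitian, so
\[
(\sigma_3\rho(1-\Pi)v,h_0)=(v,\sigma_3f_0)=(\sigma_3v_\tau,\phi).
\]
Taking the supremum over $h_0$, we get
\[
\min\big(1,||\tau|-1|\big)\,\la\tau\ra^{1/2}\|\rho(1-\Pi)v\|\lesssim\|v_\tau\|_\cB .
\]
Pairing the equation of $(1-\Pi)v$ with $\sigma_3\rho^2(1-\Pi)v$ gives
\[
\|\rho(1-\Pi)v\|_{H^1}\lesssim\la\tau\ra^{1/2}\|\rho(1-\Pi)v\|+\|v_\tau\| .
\]
Since $|m(\tau)|\lesssim\min(1,||\tau|-1|)$, we obtain $|m(\tau)|\,\|\rho(1-\Pi)v\|_{H^1}\lesssim\|v_\tau\|_\cB$.

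The function $m_\tau(s)=\frac{m(s)-m(\tau)}{s-\tau}$ is $O(\la s\ra^{-1})$ uniformly in $\tau$. So $m_\tau(\cH)$ is uniformly bounded from $L^2$ to $H^2$. As $m(\cH)v=m(\tau)v+m_\tau(\cH)v_\tau$, we conclude that
\[
\|\rho\,m(\cH)(1-\Pi)v\|_{H^1}\lesssim\|(\cH-\tau)v\|_\cB .
\]
Finally, let $f$ be as in the proposition, with $F=\partial_tf-\tilde Af$ in $\cY$. We apply the last estimate to $v=\int e^{i\tau t}f(t)\,dt$. It satisfies $(\cH-\tau)v=-i\int e^{i\tau t}F(t)\,dt$, and hence belongs to $H^2$. Plancherel's theorem in time and Minkowski's inequality complete the proof. \qed

\end{document}
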